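\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}

\title{Sharp points and the Hadwiger covering number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hadwiger's conjecture says that $2^d$ translates of the interior of a
$d$-dimensional convex body suffice to cover the body. For centrally
symmetric bodies, Rogers's bound of order $2^d d\log d$ has stood since the
1960s. We improve its order of magnitude by proving that $18d\,2^d$
translates suffice. More generally, if the largest centrally symmetric convex
subset of a convex body occupies a fraction $2^{-\alpha}$ of its volume, then
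$O(2^d d\log(2+\alpha))$ translates suffice. The proof does not use a
covering of space. It rests on a dichotomy for boundary points: blunt points
are unusually easy to illuminate, and sharp points are few.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $K$ be a convex body in Euclidean space $\E^d$, $d\ge2$. The {\it Hadwiger
covering number} $H_c(K)$ is the least number of translates of $K$ needed to
cover some neighborhood of $K$. G.~Fejes T\'oth, G.~Kuperberg and
W.~Kuperberg \cite[Sec.~5]{FKK} showed that it governs the local improvement
of coverings: in every sufficiently dense covering of $\E^d$ by translates of
$K$, some $H_c(K)+1$ members can be exchanged for $H_c(K)$ translates. How
large this number can be is one of the central open problems of the subject
\cite{H,BK}.

\begin{conjecture}[Hadwiger]\label{chadwiger}
Every convex body $K$ in $\E^d$ satisfies $H_c(K)\le 2^d$.
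\end{conjecture}

The cube attains this value. The classical upper bound is due to Rogers (see
\cite[Sec.~5]{FKK} and \cite{RZ}). If $V$ denotes volume and $\vartheta_T(K)$
the translative covering density, then
\begin{equation}\label{erogers}
H_c(K)\le\frac{V(K-K)}{V(K)}\,\vartheta_T(K),\qquad
\vartheta_T(K)\le d\log d+d\log\log d+5d .
\end{equation}
The volume ratio is $2^d$ for centrally symmetric bodies and can be as large
as $\binom{2d}{d}$ in general.

Recent work has concentrated on this ratio. Define the {\it asymmetry} of $K$
by
$$\alpha(K)=\min_x\ \log_2\frac{V(K)}{V(K\cap(2x-K))},$$
so that $2^{-\alpha(K)}$ is the K\"ovner--Besicovitch measure of symmetry. The
denominator vanishes for $x\notin K$ and its integral is $2^{-d}V(K)^2$, hence
$0\le\alpha(K)\le d$. Huang, Slomka, Tkocz and Vritsiou \cite{HSTV} combined
the bound $H_c(K)=O(2^{d+\alpha(K)}d\log d)$ with a better estimate of
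$\alpha(K)$. Campos, van Hintum, Morris and Tiba \cite{CHMT}, together with the
solution of the slicing problem \cite{KL}, brought this approach to $(4-c)^d$
for large $d$, with an absolute constant $c>0$. We also recall a preprint of
2026, due to Gorodzha \cite{Go}, which we have not been able to consult and
quote from memory. By minimizing an overlap energy, it proves Nasz\'odi's
fractional version \cite{N} of Conjecture~\ref{chadwiger} and deduces
\begin{equation}\label{eknown}
H_c(K)\le(1+o(1))\,2^d d\log d
\end{equation}
for all convex bodies. We treat both statements as known and claim no priority
for them.

All of these bounds retain the factor $d\log d$. For general centrally
symmetric bodies we know of no improvement in the order of (\ref{erogers}).
Nor can one come from a better uniform bound for $\vartheta_T$: according to
\cite{O}, in every large dimension there is a centrally symmetric convex body
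with $\vartheta_T(K)\ge c\,d\log d$. Our main result shows that the logarithm
is nevertheless unnecessary in Hadwiger's problem.

\begin{theorem}\label{thsymmetric}
Every centrally symmetric convex body $K$ in $\E^d$ satisfies
$$H_c(K)\le 18\,d\,2^d.$$
\end{theorem}

The improvement is lost only slowly as symmetry is given up.

\begin{theorem}\label{thgeneral}
Every convex body $K$ in $\E^d$ satisfies
$$H_c(K)\le\bigl(26+7\log(2+\alpha(K))\bigr)\,d\,2^d.$$
\end{theorem}

Theorem~\ref{thgeneral} improves the order of (\ref{eknown}) whenever
$\alpha(K)=d^{o(1)}$. For the most asymmetric bodies it only recovers that
order, and we do not prove Conjecture~\ref{chadwiger} itself.

The standard probabilistic argument illuminates a net of $d^{\Theta(d)}$
boundary points by random directions, and the logarithm of this number is the
factor $d\log d$. We sort the points of the net by their bluntness $s$. In
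Section~\ref{sblunt} we show that the chance of illuminating a point grows
rapidly with $s$. In Section~\ref{ssharp} we show that only $(Cs)^{2d}$ points
have bluntness at most $s$, and Theorem~\ref{thsymmetric} follows.
Theorem~\ref{thgeneral} is proved in Section~\ref{sgeneral}. The counting
argument owes its idea to work on approximation by polytopes, where caps of a
body are compared with caps of its polar by means of volume products; see
\cite{AAFM,NNR}.

\subsection{Tools}

Let $\sigma_d$ be the volume of the unit ball, and let $A^\circ$ be the polar
of $A$. Besides the Brunn--Minkowski inequality we use three published
results, each concerning a convex body $A\subset\E^d$.

\begin{description}
\item[(i)] (Blaschke--Santal\'o; see \cite{S}.) If the centroid of $A$ is the
origin, then $V(A)V(A^\circ)\le\sigma_d^2$.

\item[(ii)] (G.~Kuperberg \cite{Ku}.) If $A=-A$, then
$V(A)V(A^\circ)\ge\pi^d/d!\ge2^{-d}\sigma_d^2$.

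\item[(iii)] (Rogers--Shephard \cite{RS}.) If $A$ contains the origin, then
$V(\conv(A\cup-A))\le2^dV(A)$.
\end{description}

A vector $z$ {\it illuminates} a point $x\in\partial K$ if $x+\varepsilon z$ is
interior to $K$ for all small $\varepsilon>0$. By the separation theorem, this
happens if $\ip nz<0$ for every nonzero outer normal $n$ of $K$ at $x$.

If each boundary point is illuminated by one of $z_1,\dots,z_N$, then
$H_c(K)\le N$. Indeed, by compactness and convexity, the interiors of the
bodies $K-\varepsilon z_i$ cover $\partial K$ for all small $\varepsilon$. For
small $\varepsilon$ they also share an interior point of $K$, so by convexity
they cover $K$.

\section{Blunt points}
\label{sblunt}

The following notation is used for the rest of the paper. Put $\delta=1/d$ and
$\alpha=\alpha(K)$. Translate $K$ so that the body $B=K\cap(-K)$ has volume
$2^{-\alpha}V(K)$; in the centrally symmetric case $B=K$. Distances are
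measured in the norm whose unit ball is $B$. Let $h$ be the support function
of $K$. Since $B\subset K$, we have $h(n)\ge1$ for $n\in\partial B^\circ$.

For $a\in\partial K$ define
$$t_a(\theta)=h(\theta)-\ip\theta a,\qquad
A_a=\{\theta\in B^\circ: t_a(\theta)\le\delta\}.$$
The function $t_a$ is nonnegative, convex and positively homogeneous. Thus
$A_a$ is a convex body with the origin in its interior. It consists of the
approximate outer normals at $a$. Let
$$S_a=\{y:|\ip\theta y|\le1\text{ for all }\theta\in A_a\}
=\bigl(\conv(A_a\cup-A_a)\bigr)^\circ .$$
This is a centrally symmetric convex body containing $B$. The {\it bluntness}
of $a$ is the number
$$s(a)=\left(\frac{V(S_a)}{V(B)}\right)^{1/d}\ge1 .$$
For example, a vertex of the cube has bluntness $1$, while a boundary point of
the Euclidean ball has bluntness of order $\sqrt d$.

We say that a vector $z$ {\it serves} $a$ if $\ip nz<0$ for every
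$n\in A_a\cap\partial B^\circ$. Fix a maximal set $\N\subset\partial K$ whose
points have mutual distances at least $\delta$. It is finite.

\begin{lemma}\label{lserve}
If each point of $\N$ is served by one of $N$ given vectors, then
$H_c(K)\le N$.
\end{lemma}

\begin{proof}
Let $x\in\partial K$, and choose $a\in\N$ within distance $\delta$ of $x$. An
outer normal $n$ at $x$, scaled to lie in $\partial B^\circ$, satisfies
$t_a(n)=\ip n{x-a}\le\delta$, so it belongs to $A_a$. Therefore a vector that
serves $a$ illuminates $x$.
\end{proof}

\begin{lemma}\label{lblunt}
A vector chosen uniformly at random from $-(2-\delta)K$ serves a given point
$a\in\partial K$ with probability at least
$$2^{-\alpha}\left(\frac{1-2\delta+\delta s(a)}{2-\delta}\right)^d.$$
\end{lemma}

\begin{proof}
Consider the convex body
$$Z=(1-2\delta)B+\delta S_a-a,$$
and let $z=(1-2\delta)w+\delta y-a$ with $w\in B$ and $y\in S_a$.

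If $n\in A_a\cap\partial B^\circ$, then $\ip nw\le1$, $\ip ny\le1$ and
$\ip na\ge h(n)-\delta$. Hence
$$\ip nz\le(1-2\delta)+\delta-(h(n)-\delta)=1-h(n)\le0 .$$
It follows that every interior point of $Z$ serves $a$.

Next, let $n\in\partial B^\circ$ be arbitrary, and put $t=t_a(n)$. The vector
$\delta n/\max(\delta,t)$ belongs to $A_a$, so
$\delta|\ip ny|\le\max(\delta,t)\le\delta+t$. Consequently
$$\ip n{-z}\le(h(n)-t)+(1-2\delta)+(\delta+t)=h(n)+1-\delta
\le(2-\delta)h(n).$$
Thus $Z\subset-(2-\delta)K$.

Finally, the Brunn--Minkowski inequality gives
$$V(Z)\ge(1-2\delta+\delta s(a))^d\,V(B).$$
Dividing by $(2-\delta)^dV(K)$, we obtain the lemma.
\end{proof}

We shall use the elementary estimate
\begin{equation}\label{enumber}
\left(\frac{1-\delta}{2-\delta}\right)^d
=2^{-d}\left(1+\frac1{2d-2}\right)^{-d}\ge\frac49\,2^{-d}.
\end{equation}
It is an equality for $d=2$, and for $d\ge3$ it follows from $e^{3/4}<9/4$.

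\section{Sharp points}
\label{ssharp}

A point of small bluntness has a large set of approximate normals, and there
is room in $B^\circ$ for only a limited number of such sets. The sets $A_a$
are not disjoint, but their central parts overlap with controlled
multiplicity.

\begin{lemma}\label{lsharp}
For every $s\ge1$, at most $(320s^2)^d$ points $a\in\N$ satisfy $s(a)\le s$.
\end{lemma}

\begin{proof}
Let $a\in\N$ with $s(a)\le s$. By (iii) and (ii),
\begin{equation}\label{evolume}
V(A_a)\ge2^{-d}V(S_a^\circ)\ge\frac{\sigma_d^2}{4^dV(S_a)}
\ge\frac{\sigma_d^2}{(4s)^dV(B)}.
\end{equation}
Let $g$ be the centroid of $A_a$, and put
$$C_a=\tfrac12(A_a+g)\subset A_a,\qquad Q_a=(A_a-g)^\circ .$$
Applying (i) to $B$ and to $A_a-g$, we deduce from (\ref{evolume}) that
\begin{equation}\label{etwo}
V(C_a)\ge\frac{V(B^\circ)}{(8s)^d}
\qquad\text{and}\qquad V(Q_a)\le(4s)^dV(B).
\end{equation}

We claim that a point $\theta\in C_a$ belongs to $A_b$ for at most $(40s)^d$
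points $b\in\N$. Write $\theta=\frac12(\theta_0+g)$ with $\theta_0\in A_a$,
and suppose that $\theta\in A_b$. Given any $\theta_1\in A_a$, the point
$\theta'=\frac12(\theta_0+\theta_1)$ also lies in $A_a$. Therefore
$$\ip{\theta'}{b-a}=t_a(\theta')-t_b(\theta')\le\delta,\qquad
\ip{\theta}{a-b}=t_b(\theta)-t_a(\theta)\le\delta .$$
Since $\theta'-\theta=\frac12(\theta_1-g)$, adding these inequalities gives
$\ip{\theta_1-g}{b-a}\le4\delta$. As $\theta_1\in A_a$ was arbitrary,
$$b\in a+4\delta Q_a .$$
Moreover, $A_a-g\subset2B^\circ$, so $B\subset2Q_a$. Hence the body
$b+\frac\delta2B$ is contained in $a+5\delta Q_a$. For distinct $b\in\N$ these
bodies have disjoint interiors. By (\ref{etwo}), their number is at most
$$\frac{(5\delta)^dV(Q_a)}{(\delta/2)^dV(B)}\le(40s)^d,$$
as claimed.

Now consider the sets $C_a$ for all $a\in\N$ with $s(a)\le s$. They lie in
$B^\circ$, and since $C_b\subset A_b$, the claim shows that no point belongs
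to more than $(40s)^d$ of them. By (\ref{etwo}), there are at most
$(8s)^d(40s)^d$ such sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thsymmetric}]
Here $\alpha=0$. Choose $18d\,2^d$ vectors independently and uniformly from
$-(2-\delta)K$. For each integer $j\ge1$, let $\N_j$ be the set of points
$a\in\N$ with $j\le s(a)<j+1$. By Lemma~\ref{lsharp},
$$|\N_j|\le\bigl(320(j+1)^2\bigr)^d.$$
By Lemma~\ref{lblunt} and (\ref{enumber}), one random vector serves a given
point of $\N_1$ with probability at least $\frac49\,2^{-d}$. For a point of
$\N_j$ with $j\ge2$, the probability is at least
\begin{equation}\label{egain}
2^{-d}\left(1+\frac{j-2}d\right)^d\ge(j-1)\,2^{-d}.
\end{equation}
Since $1-p\le e^{-p}$, the expected number of points of $\N$ served by none of
the chosen vectors is at most
$$\bigl(1280\,e^{-8}\bigr)^d
+\sum_{j\ge2}\bigl(320(j+1)^2e^{-18(j-1)}\bigr)^d<0.43+0.01<1 .$$
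So for some choice of the vectors every point of $\N$ is served, and
Lemma~\ref{lserve} completes the proof.
\end{proof}

\section{Bodies without a center}
\label{sgeneral}

In general, Lemma~\ref{lblunt} loses a factor of $2^{\alpha}$. Points whose
bluntness exceeds $\alpha$ by a sufficient margin can absorb this loss. For
the remaining points we need a different distribution of directions. It is
supplied by the overlap energy argument mentioned in the introduction, for
which we refer to \cite{Go}. We give a full proof in the finite form that we
need.

\begin{lemma}\label{lenergy}
There is a probability measure $\mu$ on $\E^d$ such that a vector drawn from
$\mu$ serves each given point of $\N$ with probability at least
$\frac49\,2^{-d}$.
\end{lemma}

\begin{proof}
Let $L=(1-\delta)K$. If $z\in L-a$ and $n\in A_a\cap\partial B^\circ$, then
$$\ip nz\le(1-\delta)h(n)-(h(n)-\delta)=\delta(1-h(n))\le0 .$$
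Thus every interior point of $L-a$ serves $a$.

For $a,b\in\N$ put $c(a,b)=V((L-a)\cap(L-b))$. Translating by $a+b$, we see
that also $c(a,b)=V((L+a)\cap(L+b))$. Let $p=(p_a)_{a\in\N}$ be a probability
vector that minimizes
$$E(p)=\sum_{a,b}p_ap_b\,c(a,b)=\int\Bigl(\sum_ap_a\mathbf 1_{L+a}\Bigr)^2 .$$
The function $\sum_ap_a\mathbf 1_{L+a}$ has integral $V(L)$ and vanishes
outside $(2-\delta)K$. By the Cauchy--Schwarz inequality and (\ref{enumber}),
$$E(p)\ge\frac{V(L)^2}{(2-\delta)^dV(K)}\ge\frac49\,2^{-d}\,V(L).$$
Moving $p$ toward the point mass at $a$ cannot decrease $E$, so
$$\sum_bp_b\,c(a,b)\ge E(p)\qquad\text{for every }a\in\N.$$
Let $\mu$ have the density $V(L)^{-1}\sum_bp_b\mathbf 1_{L-b}$. Then
$\mu(L-a)\ge E(p)/V(L)$ for every $a\in\N$, and the boundary of $L-a$ has
$\mu$-measure zero. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thgeneral}]
Put $s_0=2+\alpha$ and $M=2560s_0^2$. Let $\N_0$ be the set of points $a\in\N$
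with $s(a)<2s_0$. For $j\ge1$, let $\N_j$ now be the set of points with
$2^js_0\le s(a)<2^{j+1}s_0$. By Lemma~\ref{lsharp},
$$|\N_j|\le\bigl(\tfrac12\,4^jM\bigr)^d\qquad\text{for all }j\ge0.$$

First draw $\lceil\frac94\,d\,2^d\log M\rceil$ independent vectors from the
measure of Lemma~\ref{lenergy}. A given point of $\N_0$ is left unserved with
probability at most $M^{-d}$. The expected number of such points is therefore
at most $2^{-d}<1$, and some choice of these vectors serves all of $\N_0$.

Next, let $a\in\N_j$ with $j\ge1$. Then $s(a)\ge2+\alpha+r$, where
$r=2(2^j-1)$. Because $0\le\alpha\le d$, we have $(1+\alpha/d)^d\ge2^\alpha$.
Hence the probability in Lemma~\ref{lblunt} is at least
$$2^{-d-\alpha}\left(1+\frac{\alpha+r}d\right)^d
=2^{-d-\alpha}\left(1+\frac\alpha d\right)^d
\left(1+\frac r{d+\alpha}\right)^d
\ge2^{-d}\left(1+\frac r2\right)=2^{j-d}.$$
Draw $\lceil d\,2^d\log M\rceil$ vectors independently and uniformly from
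$-(2-\delta)K$. Since $2^j-1\ge j$, the expected number of points outside
$\N_0$ that they leave unserved is at most
$$\sum_{j\ge1}\bigl(\tfrac12\,4^jM^{1-2^j}\bigr)^d
\le\sum_{j\ge1}\left(\frac4M\right)^{j}<1 .$$
So some choice of these vectors serves all the remaining points.

By Lemma~\ref{lserve},
$$H_c(K)\le\tfrac{13}4\,d\,2^d\log M+2 .$$
We have $\frac{13}4\log M<25.6+7\log s_0$ and $2\le\frac14\,d\,2^d$, which
gives the stated bound.
\end{proof}

\section{Remarks and open problems}
\label{sopen}

Following \cite{FKK}, call a covering $n$-reduced if it ceases to be a
covering however $n$ of its members are exchanged for $n-1$ copies of the
body. Let $l(K)$ be the least $n$ for which the $n$-reduced coverings by
congruent copies of $K$ have bounded density, and let $l_T(K)$ be the
corresponding number for translates. It is proved in \cite[Sec.~5]{FKK} that
both are at most $H_c(K)+1$. Our theorems therefore apply to them as well. In
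particular,
$$l(K)\le18\,d\,2^d+1\qquad\text{and}\qquad l_T(K)\le18\,d\,2^d+1$$
for every centrally symmetric convex body $K$ in $\E^d$.

The proof of Theorem~\ref{thsymmetric} also locates the remaining obstacle to
Conjecture~\ref{chadwiger} for centrally symmetric bodies. The probability in
Lemma~\ref{lblunt} is at most $1$, so $s(a)\le d+1$. In this range the left
side of (\ref{egain}) is at least $2^{j-2-d}$. Repeating the proof with this
estimate shows that, for large $d$, some $\lfloor2^d/d\rfloor$ vectors serve
all points of $\N$ of bluntness at least $3\log d$. By Lemma~\ref{lsharp},
the part of the boundary that these vectors fail to illuminate is covered by
at most $(54\log d)^{2d}$ translates of $\frac1dK$.

Two questions suggest themselves. First, does the bound $H_c(K)=O(d\,2^d)$
hold for all convex bodies? It would suffice to find one distribution of
directions that has the gain of Lemma~\ref{lblunt} without the factor
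$2^{-\alpha}$.

Second, is $H_c(K)=O(2^d)$, at least in the centrally symmetric case? The
factor $d$ in Theorem~\ref{thsymmetric} is the logarithm of the bound $C^d$
for the number of points of bounded bluntness. The cube already has $2^d$ such
points, so a better value of $C$ in Lemma~\ref{lsharp} would not by itself
remove this factor. One would have to show that the sharp points fall into not
many more than $2^d$ groups, each about as easy to illuminate as a single
point.

\begin{thebibliography}{CHMT}

\bibitem[AAFM]{AAFM} R. Arya, S. Arya, G. D. da Fonseca and D. M. Mount,
{\it Optimal bound on the combinatorial complexity of approximating
polytopes}, ACM Trans. Algorithms {\bf 18} (2022).

\bibitem[BK]{BK} K. Bezdek and M. A. Khan, {\it The geometry of homothetic
covering and illumination}, in: Discrete Geometry and Symmetry, Springer,
2018, 1--30.

\bibitem[CHMT]{CHMT} M. Campos, P. van Hintum, R. Morris and M. Tiba,
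{\it Towards Hadwiger's conjecture via Bourgain slicing}, Int. Math. Res.
Not. (2024).

\bibitem[FKK]{FKK} G. Fejes T\'oth, G. Kuperberg and W. Kuperberg,
{\it Highly saturated packings and reduced coverings}, Monatsh. Math.
{\bf 125} (1998), 127--145.

\bibitem[Go]{Go} Y. Gorodzha, {\it Fractional illumination and the optimal
exponential rate in Hadwiger's covering conjecture}, preprint, 2026. (Cited
from memory; no proof here depends on it.)

\bibitem[H]{H} H. Hadwiger, {\it Ungel\"oste Probleme Nr.~20}, Elem. Math.
{\bf 12} (1957), 121.

\bibitem[HSTV]{HSTV} H. Huang, B. A. Slomka, T. Tkocz and B.-H. Vritsiou,
{\it Improved bounds for Hadwiger's covering problem via thin-shell
estimates}, J. Eur. Math. Soc. {\bf 24} (2022), 1431--1448.

\bibitem[KL]{KL} B. Klartag and J. Lehec, {\it Affirmative resolution of
Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. {\bf 35}
(2025).

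\bibitem[Ku]{Ku} G. Kuperberg, {\it From the Mahler conjecture to Gauss
linking integrals}, Geom. Funct. Anal. {\bf 18} (2008), 870--892.

\bibitem[N]{N} M. Nasz\'odi, {\it Fractional illumination of convex bodies},
Contrib. Discrete Math. {\bf 4} (2009), 83--88.

\bibitem[NNR]{NNR} M. Nasz\'odi, F. Nazarov and D. Ryabogin, {\it Fine
approximation of convex bodies by polytopes}, Amer. J. Math. {\bf 142}
(2020), 809--820.

\bibitem[O]{O} OpenAI, {\it Translative covering densities of order
$n\log n$}, preprint, 2026, github.com/openai/math.

\bibitem[RS]{RS} C. A. Rogers and G. C. Shephard, {\it Convex bodies
associated with a given convex body}, J. London Math. Soc. {\bf 33} (1958),
270--281.

\bibitem[RZ]{RZ} C. A. Rogers and C. Zong, {\it Covering convex bodies by
translates of convex bodies}, Mathematika {\bf 44} (1997), 215--218.

\bibitem[S]{S} R. Schneider, {\it Convex Bodies: The Brunn--Minkowski
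Theory}, second edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
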